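\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,hcentering,vcentering]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theoremx}{Theorem}
\newtheorem{corollaryx}{Corollary}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\renewcommand{\thecorollaryx}{\Alph{corollaryx}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rot}{rot}

\begin{document}

\title{\textbf{Orbits asymptotic to quasiperiodic tori for autonomous real analytic convex Hamiltonians}}
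\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2018, B. Fayad and R. Krikorian asked for a real analytic Hamiltonian with a non-resonant Lagrangian quasiperiodic torus that attracts an orbit. Such orbits were known for non-analytic Hamiltonians, and for analytic ones subject to an external perturbation that decays in time.

We construct autonomous real analytic examples for every non-resonant frequency vector in four or more degrees of freedom. They are strictly convex in the actions, and every neighbourhood of the torus contains an orbit homoclinic to it. They come from nearly integrable symplectic maps in which any two tori of a large family of KAM tori are joined by a heteroclinic orbit. The decay in time is replaced by the decay of one of the actions, which the dynamics itself produces.
\end{abstract}

\section{Introduction}

KAM theory provides nearly integrable Hamiltonian systems with many invariant tori supporting quasiperiodic motions. When the Hamiltonian is real analytic and convex in the actions, an orbit that starts near a Diophantine torus stays near it for a doubly exponentially long time~\cite{MG95,BFN17}. This work concerns infinite times. We ask whether an orbit can converge to such a torus.

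Let $\T=\R/\Z$. On a neighbourhood of $\T^d\times\{0\}$ in $\T^d\times\R^d$, we consider a Hamiltonian
\begin{equation}\label{Kol}
H(\vartheta,I)=\Omega\cdot I+O(|I|^2).
\end{equation}
The torus $\T^d\times\{0\}$ is Lagrangian and invariant, with frequency vector $\Omega$. It is \emph{non-resonant} if $k\cdot\Omega\ne0$ for all $k\in\Z^d\setminus\{0\}$. The following definition applies to flows and to maps.

\begin{definition}
An invariant torus $\cT$ attracts an orbit $z_t$ if the orbit is not contained in $\cT$ and $\dist(z_t,\cT)\to0$ when $t\to+\infty$. The orbit is homoclinic to $\cT$ if the same holds also when $t\to-\infty$. It is heteroclinic from $\cT^-$ to a disjoint torus $\cT^+$ if $\dist(z_t,\cT^\pm)\to0$ when $t\to\pm\infty$.
\end{definition}

In their ICM survey~\cite[Section 4.1]{FK18}, B. Fayad and R. Krikorian ask for an analytic Hamiltonian having a non-resonant elliptic equilibrium, or a non-resonant Lagrangian quasiperiodic torus, that attracts an orbit. We deal with the case of tori.

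Much is known without analyticity. R. Douady~\cite{Dou88} constructed smooth Lyapunov unstable examples with non-degenerate torsion. J. Zhang and C.-Q. Cheng~\cite{ZC13} found finitely differentiable convex nearly integrable systems with orbits asymptotic to a KAM torus. Orbits accumulating on many tori were obtained by V. Kaloshin and M. Saprykina~\cite{KS12} and by M. Guardia and V. Kaloshin~\cite{GK14}. B. Fayad, J.-P. Marco and D. Sauzin~\cite{FMS20} gave Gevrey symplectic maps of $\R^6$ whose non-resonant elliptic fixed point attracts an orbit.

In the analytic category, the first Lyapunov unstable non-resonant equilibria and tori are due to B. Fayad~\cite{Fay18} and to G. Farr\'e and B. Fayad~\cite{FF19}. These works do not produce an attracted orbit, and their examples have degenerate torsion. Recently, B. Fayad, J. Paradela, M. Saprykina and T. M.-Seara~\cite{FPSS26} proved a density theorem for Lyapunov unstable elliptic equilibria among locally integrable analytic Hamiltonians. We know of no analytic example in the literature in which a non-resonant Lagrangian torus attracts an orbit.

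Things are different if the Hamiltonian depends on time. A. Fortunati and S. Wiggins~\cite{FW14} and M. Canadell and R. de la Llave~\cite{CdlL15} obtained solutions converging to quasiperiodic ones for small perturbations that decay exponentially. D. Scarcella~\cite{Sca22} allowed polynomial decay and removed the smallness assumption (see~\cite{ST26} for lower dimensional tori). In~\cite{Sca22}, \emph{decay replaces smallness}. However small a proof needs the perturbation to be, it is enough to wait, and the frequency needs no arithmetic condition.

In this paper, we obtain a similar effect in an autonomous system and answer the question of Fayad and Krikorian for tori when $d\ge4$, within the class of convex Hamiltonians. Our orbits approach the torus along infinitely many resonances of increasing order. Each of them can be used only if a certain coupling is below a threshold, on which we have no estimate. In the smooth category one would design a separate perturbation for each resonance, but analyticity forbids this. We use a single coupling, whose size is a power of one of the actions, and we let the orbit lower this action before it enters each new resonance.

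The other ingredients have the following origins. An action is used as a parameter in~\cite{EFK15,Fay18,FF19}, where it is a constant of motion. Couplings that vanish on an invariant set go back to Arnold~\cite{Arn64}. Our variational scheme is a version of Mather's~\cite{Mat93}, in the line of~\cite{Bes96,CY04,Ber08}. The use of homoclinic excursions in one factor to cross the invariant circles of another appears in~\cite{Moe02,LC07} and, for analytic maps, in~\cite{GT17}. We give a direct proof, because we must localize the orbit at all times and because the factor that makes the excursions may be much less hyperbolic than the factor that is moved.

\section{Results}

We begin with symplectic maps and then turn to Hamiltonian flows.

\subsection{Discrete case}

We fix $n\ge3$, $\sigma>0$ and a vector $\omega\in\R^n$ with irrational coordinates, and we let $m=n-1$. We perturb the integrable map
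\[
\Psi_0:\T^n\times\R^n\to\T^n\times\R^n,\qquad \Psi_0(\theta,r)=(\theta+r,r).
\]
We denote by $|\cdot|_\sigma$ the supremum norm on the set where the imaginary parts of all the variables are at most $\sigma$ in absolute value. Let $\cA_k$ be the closure, for $|\cdot|_{\sigma+2}$, of the real trigonometric polynomials on $\T^k$. We consider generating functions of the form
\begin{equation}\label{S}
\begin{cases}
\displaystyle S(\theta,\theta')=\tfrac12|\theta'-\theta|^2+\sum_{j=1}^mV_j(\theta_j)s_j^2+G(\theta_1,\dots,\theta_m)\big(s_n^4+s_n^5\cos2\pi\theta_n\big),\\
s_j=\pi^{-1}\sin\pi(\theta_j'-\theta_j-\omega_j),\\
V_j\in\cA_1,\quad G\in\cA_m,\quad |V_j|_{\sigma+2}<\varepsilon,\quad |G|_{\sigma+2}<\varepsilon.
\end{cases}\tag{$*$}
\end{equation}
By Cauchy's estimates and the contraction principle, there is $\varepsilon_0=\varepsilon_0(n,\sigma)\le1/8$ such that, for $\varepsilon\le\varepsilon_0$, the relations
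\[
r=-\partial_1S(\theta,\theta'),\qquad r'=\partial_2S(\theta,\theta')
\]
define a real analytic exact symplectic diffeomorphism $\Psi(\theta,r)=(\theta',r')$ of $\T^n\times\R^n$ with
\[
|\Psi-\Psi_0|_\sigma\le C(n,\sigma)\varepsilon .
\]
We have $\Psi(\theta,\omega)=(\theta+\omega,\omega)$, so $\cT_\omega=\T^n\times\{\omega\}$ is invariant. The hypersurface $\Sigma=\{r_n=\omega_n\}$ is also invariant. On $\Sigma$, the map $\Psi$ is the product of the rotation by $\omega_n$ and of the twist maps $f_1,\dots,f_m$ of $\T\times\R$ generated by
\[
L_j(y,y')=\tfrac12(y'-y)^2+\pi^{-2}V_j(y)\sin^2\pi(y'-y-\omega_j).
\]
We take $\varepsilon_0$ so small that $\partial_1\partial_2L_j\le-1/2$.

For $\rho\in\R^m$, let $\cM(\rho)$ be the set of the points of $\Sigma$ such that, for each $j\le m$, $(\theta_j,r_j)$ lies on a minimal orbit of $f_j$ with rotation number $\rho_j$ (see Appendix~\ref{AM}). For $B\subset\R^m$ we let $\cM(B)=\bigcup_{\rho\in B}\cM(\rho)$.

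\begin{theoremx}\label{ThmA}
Let $0<\varepsilon\le\varepsilon_0$. For a residual set of $(V_1,\dots,V_m)$ in~\eqref{S} and, for each of them, a residual set of $G$, the map $\Psi$ has the following property. Let $(B_k)_{k\in\Z}$ be open balls of $\R^m$ with $B_k\cap B_{k+1}\ne\emptyset$, and let $\delta_k>0$. Then there exist an orbit $(z_t)_{t\in\Z}$ and a strictly increasing sequence of integers $(t_k)_{k\in\Z}$ such that
\[
\dist\big(z_t,\cM(B_k)\big)\le\delta_k\qquad\text{for all } t_k\le t<t_{k+1}.
\]
\end{theoremx}

We call \emph{product torus} a set $\mathcal C_1\times\dots\times\mathcal C_m\times(\T\times\{\omega_n\})$, where $\mathcal C_j$ is the graph of a continuous function on $\T$, invariant by $f_j$, with irrational rotation number. The torus $\cT_\omega$ is one of them.

\begin{corollaryx}\label{CorA}
Let $\Psi$ be as in Theorem~\ref{ThmA}.
\begin{enumerate}
\item Every neighbourhood of a product torus contains an orbit homoclinic to it.
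\item There is a heteroclinic orbit from any product torus to any other.
\item There is an orbit whose forward limit set contains every product torus on which all orbits are dense.
\end{enumerate}
\end{corollaryx}

For small $\varepsilon$, the KAM theorem~\cite{Pos82}, applied to each $f_j$, shows that the tori in the last item fill a set of positive measure in $\Sigma$.

\subsection{Continuous case}

\begin{theoremx}\label{ThmB}
Let $d\ge4$ and let $\Omega\in\R^d$ be non-resonant. There exists a real analytic Hamiltonian $H$ of the form~\eqref{Kol}, with $\partial_I^2H$ positive definite, such that every neighbourhood of $\T^d\times\{0\}$ contains an orbit homoclinic to this torus. In particular, the torus attracts an orbit and is Lyapunov unstable.
\end{theoremx}

The statement is false for $d=2$ and Diophantine $\Omega$, since invariant tori then accumulate on both sides of the given one in its energy level. We do not settle the case $d=3$. We also point out that our orbits converge to the torus as a set. Unlike the solutions in~\cite{Sca22}, they are not claimed to have an asymptotic phase.

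\section{Minimizers and gates}\label{Gates}

In this section, $S$ is any function as in~\eqref{S} with $\varepsilon\le\varepsilon_0$. We reduce the construction of orbits to a local property, the existence of gates.

A \emph{configuration} is a sequence $\theta=(\theta_t)_{t\in\Z}$ in $\R^n$. From now on its coordinates are written $\theta_t^j$. We let
\[
z_t(\theta)=\big(\theta_t \bmod\Z^n,\,-\partial_1S(\theta_t,\theta_{t+1})\big).
\]
We say that $\theta$ is \emph{stationary} at $t$ if $\partial_2S(\theta_{t-1},\theta_t)+\partial_1S(\theta_t,\theta_{t+1})=0$. This is equivalent to $z_t(\theta)=\Psi(z_{t-1}(\theta))$. Convergence of configurations always means pointwise convergence after translations by vectors of $\Z^n$.

A \emph{variation} of $\theta$ on $[a,b]$ is a configuration equal to $\theta_t$ for $t\le a$ and to $\theta_t+k$ for $t\ge b$, for some $k\in\Z^n$. For $c\in\R^n$ we let
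\[
S^c(\theta,\theta')=S(\theta,\theta')-c\cdot(\theta'-\theta).
\]
A variation changes only finitely many terms of the formal sum $\sum_tS^c(\theta_t,\theta_{t+1})$, which we call the action. A configuration $\theta$ in a set $\cU$ is a \emph{$c$-minimizer in $\cU$} if no variation that belongs to $\cU$ lowers the action. It is \emph{free} if $\cU$ is the set of all configurations.

\begin{definition}
Let $E\subset\{1,\dots,m\}$, let $Y=(Y^j)_{j\in E}$ be real sequences with bounded increments, let $0<\eta<1/4$ and let $T\ge1$ be an integer. The tube of centre $Y$, width $\eta$ and length $T$ is the set of the configurations $\theta$ for which there are integers $k_j$ with
\[
|\theta^j_t-Y^j_t-k_j|\le\eta\qquad\text{for all } j\in E,\ |t|\le T.
\]
A configuration of the tube is interior if these inequalities are strict. For $E=\emptyset$ there is no constraint.
\end{definition}

Adding the same integer to $\theta^j_t$ for all $t>s$ is a variation on $[s,s+1]$. It preserves the tube unless $j\in E$ and $-T\le s<T$, in which case the tube itself bounds $\theta^j_{s+1}-\theta^j_s$. Moreover, $S-\frac12|\theta'-\theta|^2$ is bounded. Hence the increments of all the minimizers considered below are bounded in terms of $|c|$ and of the increments of $Y$. We use this without further mention to extract convergent subsequences.

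\begin{definition}
Let $c\in\R^n$, $1\le i\le n$, and let $O\subset\T^n\times\R^n$ be open. A gate for $(c,i,O)$ is a finite family of disjoint tubes $\cU_w$ of the same length, with union $\cU$, together with numbers $b_w$, such that
\begin{itemize}
\item[(G1)] every $c$-minimizer in $\cU$ that belongs to $\cU_w$ is interior and satisfies $\theta_0^i\notin b_w+\Z$;
\item[(G2)] the $c$-minimizers in $\cU$ and the free $c$-minimizers satisfy $z_t(\theta)\in O$ for all $t$.
\end{itemize}
\end{definition}

A gate allows us to change the $i$-th coordinate of $c$. Let $c^-,c^+\in\R^n$ differ at most in this coordinate. On $\cU$ we consider the formal sum
\begin{equation}\label{step}
A(\theta)=\sum_{t<0}S^{c^-}(\theta_t,\theta_{t+1})+\sum_{t\ge0}S^{c^+}(\theta_t,\theta_{t+1})+\Pi(\theta).
\end{equation}
Here $\Pi(\theta)=-(c_i^+-c_i^-)\{\theta_0^i-b_w\}$ on $\cU_w$, where $\{\cdot\}$ is the fractional part. At the jumps we give $\Pi$ the smaller of its two limits, so that it is lower semicontinuous. Away from the jumps, $\Pi$ cancels the term $(c^+-c^-)\cdot\theta_0$ of the two sums, up to a locally constant function. There, the critical point equations of $A$ are the equations of stationarity.

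\begin{lemma}\label{stab}
Consider a gate for $(c,i,O)$ of length $T$. There exist $\delta>0$ and $N>T$ with the following property. Let $|c^\pm-c|<\delta$, $s\in\Z$ and $\theta\in\cU_w$. Assume that no variation of $\theta$ on $[s-N,s+N]$ that belongs to $\cU$ lowers $A$. Then $z_s(\theta)\in O$. If $s=0$, then moreover $\theta$ is interior and $\theta^i_0\notin b_w+\Z$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of counterexamples with $c^\pm\to c$ and $N\to\infty$. Along it $\Pi\to0$ uniformly. Passing to a subsequence, we may assume that $w$ is constant and that either $s$ is constant or $|s|\to\infty$.

In the first case, a subsequence converges to some $\theta\in\cU_w$. Take a variation of $\theta$ in $\cU$, on an interval containing $[-T-1,T+1]$. Inserting its inner part in the counterexamples gives admissible variations of them. In the limit, we find that it does not lower the action. So $\theta$ is a $c$-minimizer in $\cU$. The conclusions are open conditions satisfied by $\theta$, which is a contradiction.

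In the second case, we shift time by $s$. Since $\cU$ and $\Pi$ are invariant by integer translations, the same argument gives a free $c$-minimizer with $z_0\notin O$. This contradicts (G2).
\end{proof}

\begin{proposition}\label{chain}
Let $(c^k)_{k\in\Z}$ be points of $\R^n$ such that $c^k$ and $c^{k+1}$ differ at most in the coordinate $i_k$, and let $O_k$ be open sets. Assume that there is a gate for $(c,i_k,O_k)$ for all $k$ and all $c\in[c^k,c^{k+1}]$. Then there exist an orbit $(z_t)$ of $\Psi$ and a strictly increasing sequence of integers $(t_k)$ such that $z_t\in\overline{O_k}$ for $t_k\le t<t_{k+1}$.
\end{proposition}
\begin{proof}
By compactness, we divide each segment into finitely many pieces, each contained in one of the balls of radius $\delta$ given by Lemma~\ref{stab}. We number all the pieces consecutively by $l\in\Z$. The $l$-th piece comes with a gate, with integers $T_l<N_l$, and with the sum~\eqref{step} in which $c^\pm$ are its endpoints. We choose integers $\dots<a_l<\tau_l<a_{l+1}<\dots$ such that
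\[
\min\{a_l-\tau_{l-1},\ \tau_l-a_l\}>2(N_{l-1}+N_l).
\]
We place the $l$-th gate and its function $\Pi$ at time $\tau_l$. For $\tau_l\le t<\tau_{l+1}$ we use $S^c$, where $c$ is the common endpoint of the pieces $l$ and $l+1$.

On $[a_{-K},a_K]$, the resulting sum is lower semicontinuous, invariant by $\Z^n$ and coercive in the increments. Hence it has a minimum, with free endpoints, among the configurations that satisfy the constraints of the gates. Fix $l$ and $a_l\le s<a_{l+1}$. The interval $[s-N_l,s+N_l]$ meets the time range of no gate other than the $l$-th, and it lies in $[a_{-K},a_K]$ for $K$ large. So Lemma~\ref{stab} applies. It shows that $z_s$ belongs to the open set of the $l$-th gate. Applied at $s=\tau_l$, it shows that the minimum is interior and avoids the jump. Hence the minimum is stationary at all these $s$. A limit of a subsequence, as $K\to\infty$, gives the orbit. The $t_k$ are the $a_l$ at which a new segment begins.
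\end{proof}

\section{Proof of Theorem \ref{ThmA}}

We write
\[
\theta_t=(x_t,\varphi_t)\in\R^m\times\R,\qquad v_t=\varphi_{t+1}-\varphi_t-\omega_n,\qquad c=(\xi,\omega_n+\kappa).
\]
Let $L_j^{\xi_j}(y,y')=L_j(y,y')-\xi_j(y'-y)$. Up to an additive constant,
\begin{equation}\label{split}
S^c(\theta_t,\theta_{t+1})=\sum_{j=1}^mL_j^{\xi_j}(\theta^j_t,\theta^j_{t+1})+\tfrac12v_t^2-\kappa v_t+G(x_t)g(\varphi_t,v_t),
\end{equation}
where $g(\varphi,v)=s^4+s^5\cos2\pi\varphi$ and $s=\pi^{-1}\sin\pi v$. Since $|G|\le1/8$ and $|g|\le2v^2$,
\begin{equation}\label{quad}
\tfrac14v^2\le\tfrac12v^2+G(x)g(\varphi,v)\le\tfrac34v^2 .
\end{equation}

\subsection{Outline of the Proof of Theorem \ref{ThmA}}

The first $m$ factors feel the last one as a time-dependent perturbation of size $v_t^4$. Along minimizers, this size tends to zero with $\kappa$ (Lemma~\ref{limit}).

To change $c_i$, we keep the factors $j\le m$, $j\ne i$, near periodic orbits, except that one of them makes a heteroclinic transition. We allow two possible times for this transition, which gives two tubes. Changing the time of the transition, with all the other coordinates fixed, changes the action by a power of $v_0$ times a Melnikov sum (Lemma~\ref{delay}). This sum takes both signs. So each tube has a value of $\theta_0^i$ at which it is the worse choice, and we obtain a gate for all $\kappa>0$ below some threshold (Proposition~\ref{exist}).

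This applies in particular to $i=n$, that is, to $\kappa$ itself. Therefore, before each move, we can bring $\kappa$ below the threshold that this move requires.

\subsection{Preliminary Settings}\label{prelim}

We use the terminology of Appendix~\ref{AM}. In particular, $\rot_j(\xi_j)$ is the rotation number of the $\xi_j$-minimizers of $L_j$, and we let $\rot(\xi)=(\rot_j(\xi_j))_{j\le m}$. The \emph{second variation} at a stationary sequence $y$ is the symmetric tridiagonal operator on $\ell^2(\Z)$ obtained by linearizing $\partial_2L_j(y_{t-1},y_t)+\partial_1L_j(y_t,y_{t+1})$. Our hypothesis on the $V_j$ is the following.

\begin{itemize}
\item[(H1)] For each $j$ and each rational rotation number, the periodic minimal sequences of $L_j$ are the translates of a single one, and the second variation at every minimal sequence is invertible.
\end{itemize}

It holds on a residual set (Proposition~\ref{genV}). It implies that the periodic minimal orbits are hyperbolic, so the minimal heteroclinic sequences converge to them exponentially. It also implies that the minimal heteroclinics with given limits are isolated in a separable affine space modelled on $\ell^2$. Hence there are only countably many minimal sequences with a given rational rotation number.

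\begin{lemma}\label{anchor}
For $\rho_j$ rational, let $\xi_j(\rho_j)=\max\{\xi:\rot_j(\xi)=\rho_j\}$. There is a reduced Lagrangian $\ell_j$ for $\xi_j(\rho_j)$ for which the periodic minimal sequences of rotation number $\rho_j$, and some minimal heteroclinic $\Gamma$ between them, are null.
\end{lemma}
\begin{proof}
Let $\rho_j=p/q$. Choose $b\in\R$ that is not a point of any periodic minimal sequence with this rotation number. For $\xi>\xi_j(\rho_j)$, take a reduced Lagrangian and a null sequence $y$ as in Proposition~\ref{weak}. Since $\rot_j(\xi)>p/q$, a translate of $y$ satisfies $y_0\le b\le y_q-p$. Let $\xi$ decrease to $\xi_j(\rho_j)$ and extract a limit. We obtain a reduced Lagrangian and a null sequence $\Gamma$ of rotation number $p/q$ with $\Gamma_0\le b\le\Gamma_q-p$. By the choice of $b$, it is not periodic, so it is heteroclinic. Its periodic limits are null by continuity, and so are their translates.
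\end{proof}

Let $p_1,\dots,p_m$ be distinct primes. We consider the dense set
\[
\cQ=\Z[1/p_1]\times\dots\times\Z[1/p_m]\subset\R^m .
\]
We fix $\rho\in\cQ$ and $1\le i\le n$, and we let $E=\{1,\dots,m\}\setminus\{i\}$. This set is not empty because $n\ge3$. Let $j_0=\min E$, and let $q$ be the product of the denominators of the $\rho_j$, $j\in E$.

We define two centres $Y^0$ and $Y^1$, with values in $\R^E$. The component $j_0$ of $Y^0$ is the heteroclinic $\Gamma$ of Lemma~\ref{anchor}. Each other component is a periodic minimal sequence of $L_j$ with rotation number $\rho_j$. We let
\[
Y^1_t=Y^0_{t-q}+q(\rho_j)_{j\in E}.
\]
The two centres differ only in the component $j_0$, and $Y^1_t-Y^0_t$ decays exponentially when $|t|\to\infty$. For every Lipschitz function $F$ on $\T^E$,
\begin{equation}\label{tele}
\sum_{t\in\Z}\big(F(Y_t^1)-F(Y_t^0)\big)=0 .
\end{equation}
Indeed, a partial sum is the difference of the sums of $F(Y^0_t)$ over $q$ consecutive times at its two ends. The periods of the components are pairwise coprime. So both sums converge to the sum of $F$ over the product of the periodic orbits.

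We now introduce the Melnikov sums. If $i<n$, for any real sequence $y$, placed in the $i$-th argument of $G$, we let
\[
D(y)=\sum_{t\in\Z}\big(G(y_t,Y_t^1)-G(y_t,Y_t^0)\big).
\]
This function is continuous for pointwise convergence. If $i=n$, for $\varphi\in\T$ we let
\[
D(\varphi)=\sum_{t\in\Z}\big(G(Y_t^1)-G(Y_t^0)\big)\cos2\pi(\varphi+t\omega_n).
\]
Our hypothesis on $G$ is that the following holds for all $\rho\in\cQ$ and all $i$.

\begin{itemize}
\item[(H2)] If $i=n$, then $D$ is not identically zero. If $i<n$ and $y$ is a stationary sequence of $L_i$ whose points are distinct modulo $1$, then $D$ is non-zero on some time shift of $y$.
\end{itemize}

It holds on a residual set (Proposition~\ref{genG}).

Finally, we fix the tubes. The inverse of a bounded invertible tridiagonal operator has entries that decay exponentially away from the diagonal. Choose $\lambda>0$ such that $|Y^1_t-Y^0_t|\le Ce^{-\lambda|t|}$ and such that, for the second variation $\mathcal H$ at each component of $Y^0$ and $Y^1$, we have $|\mathcal H^{-1}(t,s)|\le Ce^{-\lambda|t-s|}$. Let $\gamma=\lambda/4$. Then $\mathcal H^{-1}$ is bounded for the weighted norm
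\[
\|\zeta\|=\sup_{t\in\Z}|\zeta_t|e^{-\gamma|t|}.
\]
We choose $\eta\in(0,1/4)$ with the following properties.
\begin{itemize}
\item[(i)] For $j\in E$, distinct points of the periodic minimal sequences of $L_j$ with rotation number $\rho_j$ are more than $3\eta$ apart. The same is true of $\Gamma_0$ and $\Gamma_{-q}$ modulo $1$.
\item[(ii)] For $j\in E$, $\eta$ is not a difference of two points of minimal sequences of $L_j$ with rotation number $\rho_j$. This excludes a countable set.
\item[(iii)] $C\eta\le1/2$, where $C$ is the constant in~\eqref{absorb} below, which does not depend on $\eta$.
\end{itemize}
For $w=0,1$, let $\cU_w(T)$ be the tube of centre $Y^w$, width $\eta$ and length $T$. By (i), the two tubes are disjoint.

\subsection{The limit of vanishing coupling}

\begin{lemma}\label{limit}
Let $\xi^k\to\xi$, $\kappa_k\to0$ and $s_k\in\Z$, and let $\theta^{(k)}$ be $(\xi^k,\omega_n+\kappa_k)$-minimizers. Assume that they are free, or that they are minimizers in $\cU_w(T_k)$ with $T_k\to\infty$ and $\xi_j^k=\xi_j(\rho_j)$ for $j\in E$. Then a subsequence of the shifted configurations $(\theta^{(k)}_{t+s_k})_{t\in\Z}$ converges to a configuration $\theta$ with $v_t=0$ for all $t$, such that $\theta^j$ is a $\xi_j$-minimizer of $L_j$ for each $j\le m$. In particular, $z_0(\theta)\in\cM(\rot(\xi))$.
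\end{lemma}
\begin{proof}
We extract a subsequence along which the shifted configurations converge and the shifted sets of constrained times converge to a set $\mathcal I$. This set is empty, a half-line or $\Z$. If it is not empty, we may assume that the shifted centres, suitably translated, converge to some $Y$ with $|\theta_t^j-Y^j_t|\le\eta$ for $t\in\mathcal I$ and $j\in E$. The components of $Y$ are null. If $\mathcal I$ is a half-line they are periodic, because $T_k\to\infty$.

The limit $\theta$ is a $(\xi,\omega_n)$-minimizer under the limit constraint, understood up to integer translations as for tubes. To see this, we insert an admissible variation of $\theta$ in the approximating configurations, as in Lemma~\ref{stab}. At the constrained times we correct it by the difference between the centres, which tends to zero.

On $[0,N]$, we can vary $\varphi$ so that $v_t$ becomes a constant of $[0,1/N)$. By~\eqref{quad}, $\sum_{0\le t<N}v_t^2\le3/N$. The same holds on every interval of length $N$, so $v_t=0$ for all $t$. Then the coupling vanishes, whatever $x$ is, and each $\theta^j$ minimizes its own action. This proves the lemma for the unconstrained components.

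It remains to treat $y=\theta^j$ when $j\in E$ and $\mathcal I\ne\emptyset$. We prove that $y$ is null for $\ell_j$. We call cost the sum of the values of $\ell_j$. A variation changes the cost and the action by the same amount.

Replacing $y$ on a long interval by an integer translate of $Y^j$, with jumps of bounded size at the two ends, is an admissible variation of bounded cost. So the total cost of $y$ is finite. Every limit of its shifts at $\pm\infty$ is therefore null, hence periodic or heteroclinic. It follows that there are times $a\to-\infty$ and $b\to+\infty$ at which the distance from $y_a$ and $y_b$ to the points of the periodic minimal sequences tends to zero. By (i), $y_a-Y_a^j\to0$ if these times $a$ belong to $\mathcal I$, and similarly for $b$.

If $\mathcal I=\Z$, we replace $y$ by $Y^j$ on $(a,b)$. The new cost on $[a,b]$ tends to zero, so $y$ is null.

Let $\mathcal I=(-\infty,t_0]$, and let $q_j$ be the denominator of $\rho_j$. By (H1), the periodic minimal sequences form an ordered family $(P^l)_{l\in\Z}$ with $P^{l+q_j}=P^l+1$. Translations act transitively on this family and preserve its order. Hence any two consecutive members are joined, always in the same direction, by a translate of the null heteroclinic of Lemma~\ref{anchor}. This translate can be shifted in time by any multiple of $q_j$. We follow $Y^j$ from $a$ to $t_0$. Then we follow fewer than $q_j$ long pieces of these heteroclinics, so as to reach, modulo $1$, the periodic sequence that passes near $y_b$ at time $b$. This is an admissible variation. Only the junctions contribute to its cost on $[a,b]$, which tends to zero. So $y$ is null. If $\mathcal I=[t_0,+\infty)$, we place the heteroclinic pieces between $a$ and $t_0$ instead.
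\end{proof}

\subsection{Changing the time of the transition}

Let $\theta\in\cU_w(T)$ and $d_t=Y_t^{1-w}-Y_t^w$. We define $\tilde\theta$ by adding $d_t$ to $(\theta^j_t)_{j\in E}$ for $|t|\le T$. It is a variation of $\theta$, it belongs to $\cU_{1-w}(T)$, and it differs from $\theta$ only in the component $j_0$. Let $\Delta(\theta)$ be the action of $\tilde\theta$ minus the action of $\theta$.

In the next lemma $\xi$ ranges in a bounded set. The implied constants do not depend on $\xi$, $\kappa$, $T$ or $\theta$.

\begin{lemma}\label{delay}
There exist $\bar v>0$ and, for $0<\kappa\le1$, integers $T(\kappa)$ tending to infinity when $\kappa\to0$, with the following property. Let $\theta$ be an interior $(\xi,\omega_n+\kappa)$-minimizer in $\cU_w(T(\kappa))$ with $\sup_t|v_t|\le\bar v$. Then $J=v_0$ is positive and
\[
\Delta(\theta)=
\begin{cases}
(-1)^wJ^4D(\theta^i)+O(J^5)&\text{if } i<n,\\
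(-1)^wJ^5D(\varphi_0)+O(J^6)&\text{if } i=n.
\end{cases}
\]
\end{lemma}
\begin{proof}
An interior minimizer is stationary at all times. We first let the length $T$ be arbitrary.

\emph{The size of the coupling.} The last equation of stationarity reads
\[
v_{t-1}+G(x_{t-1})\partial_vg(\varphi_{t-1},v_{t-1})=v_t+G(x_t)(\partial_v-\partial_\varphi)g(\varphi_t,v_t).
\]
Hence $v_{t-1}(1+O(v_{t-1}^2))=v_t(1+O(v_t^2))$. For $\bar v$ small, all the $v_t$ have the same sign, and
\begin{equation}\label{slow}
e^{-\gamma|t|/8}|J|\le|v_t|\le e^{\gamma|t|/8}|J|,\qquad |v_{t+1}-v_t|\le C|v_t|^3 .
\end{equation}
Let $N=\lceil6/\kappa\rceil$. We vary $\varphi$ on $[0,N]$ so that $v_t$ becomes a constant of $[1/N,2/N)$. By~\eqref{split} and~\eqref{quad},
\[
-\kappa\sum_{0\le t<N}v_t\le\frac3N-\kappa\le-\frac\kappa2 .
\]
So one of these $v_t$ is at least $1/(2N)$, and~\eqref{slow} gives
\[
J\ge J_\kappa:=\frac{e^{-\gamma N/8}}{2N}.
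\]
This bound does not depend on $T$. We define $T=T(\kappa)$ as the least integer with $e^{-\gamma T}\le J_\kappa^6$.

By~\eqref{slow}, we also have $|v_t-J|\le C|t|J^3e^{3\gamma|t|/8}$ and $|\varphi_t-\varphi_0-t\omega_n|\le|t|Je^{\gamma|t|/8}$. Since $\pi^{-1}\sin\pi v=v+O(v^3)$, this yields
\begin{equation}\label{gexp}
g(\varphi_t,v_t)=J^4+J^5\cos2\pi(\varphi_0+t\omega_n)+O\big(J^6e^{\gamma|t|}\big).
\end{equation}

\emph{The distance to the centre.} Let $j\in E$, let $Y$ be the component $j$ of $Y^w$, and let $\mathcal H$ be the second variation at $Y$. After an integer translation, $\zeta_t=\theta^j_t-Y_t$ satisfies $|\zeta_t|\le\eta$ for $|t|\le T$. We let $\zeta_t=0$ for $|t|>T$. Subtracting the equations of stationarity of $\theta^j$ and of $Y$, we obtain
\[
|(\mathcal H\zeta)_t|\le C\eta\max_{|s-t|\le1}|\zeta_s|+Cv_t^4\qquad\text{for }|t|<T.
\]
Moreover, $(\mathcal H\zeta)_t$ is bounded for $|t|\in\{T,T+1\}$ and vanishes for $|t|>T+1$. Applying $\mathcal H^{-1}$ and using~\eqref{slow},
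\begin{equation}\label{absorb}
\|\zeta\|\le C\big(\eta\|\zeta\|+J^4+e^{-\gamma T}\big).
\end{equation}
By (iii) and the choice of $T$,
\begin{equation}\label{zeta}
|\zeta_t|\le CJ^4e^{\gamma|t|}.
\end{equation}

\emph{The uncoupled part of $\Delta$.} Take $j=j_0$, and let $Y'$ be the component $j_0$ of $Y^{1-w}$. We use bold letters for pairs, so that $\mathbf Y_t=(Y_t,Y_{t+1})$. The terms in $\xi$ cancel, since $\tilde\theta-\theta$ has finite support. Up to $O(e^{-\lambda T})$, the contribution of $L=L_{j_0}$ to $\Delta$ is the sum over $-T\le t<T$ of
\begin{multline*}
L(\mathbf Y'_t+\boldsymbol\zeta_t)-L(\mathbf Y_t+\boldsymbol\zeta_t)\\
=\big[L(\mathbf Y'_t)-L(\mathbf Y_t)\big]+\big[\nabla L(\mathbf Y'_t)-\nabla L(\mathbf Y_t)\big]\cdot\boldsymbol\zeta_t+O\big(e^{-\lambda|t|}|\boldsymbol\zeta_t|^2\big).
\end{multline*}
The sum of the first terms telescopes because $Y$ and $Y'$ are null. The sum of the second terms telescopes because $Y$ and $Y'$ are stationary. Both leave boundary terms $O(e^{-\lambda T})$. By~\eqref{zeta}, the last terms add up to $O(J^8)$. So this contribution is $O(J^6)$.

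\emph{The coupled part of $\Delta$.} It is equal to
\[
\sum_{|t|\le T}\big(G(x_t+d_t)-G(x_t)\big)g(\varphi_t,v_t).
\]
The bracket is $O(e^{-\lambda|t|})$. By~\eqref{zeta}, replacing $(\theta^j_t)_{j\in E}$ by $Y_t^w$ changes it by $O(J^4e^{(\gamma-\lambda)|t|})$. Using~\eqref{gexp} and extending the sum to $\Z$, we obtain
\[
\Delta=(-1)^w\sum_{t\in\Z}\big(G(\theta^i_t,Y^1_t)-G(\theta^i_t,Y_t^0)\big)\big(J^4+J^5\cos2\pi(\varphi_0+t\omega_n)\big)+O(J^6),
\]
where the argument $\theta_t^i$ is absent if $i=n$. This proves the claim for $i<n$. For $i=n$, the coefficient of $J^4$ vanishes by~\eqref{tele}.
\end{proof}

\subsection{Existence of gates}

\begin{proposition}\label{exist}
Let $\rho$, $i$ and $E$ be as in Section~\ref{prelim}. Let $\xi\in\R^m$ satisfy $\xi_j=\xi_j(\rho_j)$ for $j\in E$, and let $O$ be an open set containing $\cM(\rot(\xi))$. There is $\kappa_0>0$ such that a gate for $((\xi',\omega_n+\kappa),i,O)$ exists whenever
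\[
0<\kappa\le\kappa_0,\qquad|\xi'-\xi|\le\kappa_0,\qquad\xi'_j=\xi_j\ \text{ for } j\in E.
\]
\end{proposition}
\begin{proof}
Suppose first that $i<n$ and that some $b\in\R$ is not a point of any $\xi_i$-minimizer of $L_i$. We take the unconstrained tube and the number $b$. If (G1) or (G2) failed along a sequence with $\kappa\to0$ and $\xi'\to\xi$, Lemma~\ref{limit} would give a contradiction.

In the remaining cases we take the tubes $\cU_0(T(\kappa))$ and $\cU_1(T(\kappa))$. A minimizer in their union is a minimizer in its own tube. By Lemma~\ref{limit}, applied with arbitrary times $s_k$, condition (G2) holds for $\kappa_0$ small, and $\sup_t|v_t|\to0$ uniformly when $\kappa_0\to0$. Moreover, the minimizers are interior for $\kappa_0$ small. Otherwise, choosing for $s_k$ a time of contact with the boundary of the tube, we would obtain in the limit two points of minimal sequences at distance $\eta$, against (ii). Hence Lemma~\ref{delay} applies. Since $\Delta(\theta)\ge0$ for a minimizer in the union, it remains to choose $b_w$ so that $\theta_0^i\in b_w+\Z$ forces $\Delta(\theta)<0$.

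Let $i=n$. The function $D$ has zero mean and, by (H2), is not identically zero. We choose $b_w$ with $(-1)^wD(b_w)<0$. Lemma~\ref{delay} gives the claim for $\kappa_0$ small.

Let $i<n$, and suppose that the $\xi_i$-minimizers of $L_i$ pass through every point. They are uncountably many, so their rotation number is irrational. Thus there is exactly one of them, $y^b$, with $y_0^b=b$. By compactness it depends continuously on $b$. The map $b\mapsto y_1^b$ induces a circle homeomorphism without periodic points. Let $\mu$ be an invariant probability measure. By invariance and by~\eqref{tele}, applied to $F=\int G(b,\cdot)\,d\mu(b)$,
\[
\int D(y^b)\,d\mu(b)=0 .
\]
By (H2), the continuous function $b\mapsto D(y^b)$ does not vanish identically on the support of $\mu$. So it takes both signs, and we choose $b_w$ with $(-1)^wD(y^{b_w})<0$. If $\theta_0^i\in b_w+\Z$, then by Lemma~\ref{limit} $D(\theta^i)$ tends to $D(y^{b_w})$, uniformly when $\kappa_0\to0$. Lemma~\ref{delay} gives the claim.
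\end{proof}

\subsection{Orbits with a prescribed itinerary}

Let $B_k$ and $\delta_k$ be as in Theorem~\ref{ThmA}. We choose a point of $\cQ$ in each $B_{k-1}\cap B_k$. We join it to the next one by a path in $B_k$ made of a finite, positive number of edges parallel to the axes, with vertices in $\cQ$. We number all the vertices consecutively as $(\rho^l)_{l\in\Z}$. If the edge $[\rho^l,\rho^{l+1}]$ belongs to the $k$-th path, let $O_l$ be the open $\delta_k$-neighbourhood of $\cM(B_k)$.

Let $\xi^l=(\xi_j(\rho^l_j))_{j\le m}$. The segment $[\xi^l,\xi^{l+1}]$ is parallel to an axis $i_l\le m$, and $\rot$ maps it into $[\rho^l,\rho^{l+1}]$. By Proposition~\ref{exist} and the compactness of this segment, there is $\bar\kappa_l>0$ such that, for all $0<\kappa\le\bar\kappa_l$, there are gates for
\[
\big((\xi^l,\omega_n+\kappa),n,O_l\big)\qquad\text{and}\qquad\big((\xi,\omega_n+\kappa),i_l,O_l\big),\quad\xi\in[\xi^l,\xi^{l+1}].
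\]
Let $\kappa_l=\min\{\bar\kappa_l,\bar\kappa_{l+1}\}$. We consider the path
\[
\cdots\to(\xi^l,\omega_n+\kappa_{l-1})\to(\xi^l,\omega_n+\kappa_l)\to(\xi^{l+1},\omega_n+\kappa_l)\to\cdots
\]
and we attach $O_l$ to the two segments displayed. Since $\kappa_{l-1},\kappa_l\in(0,\bar\kappa_l]$, there is a gate at each point of each segment, in the direction of that segment. Proposition~\ref{chain} gives the required orbit, and Theorem~\ref{ThmA} is proved.

\section{Proof of Corollary \ref{CorA}}

By Proposition~\ref{AMfacts}, the sets $\cM(\rho)$ are compact and pairwise disjoint, and every neighbourhood of $\cM(\rho)$ contains $\cM(\rho')$ for $\rho'$ close to $\rho$. Moreover, a product torus whose circles have rotation numbers $\rho_1,\dots,\rho_m$ is equal to $\cM(\rho)$. Indeed, the orbits on these circles are minimal, and at most one minimal sequence with a given irrational rotation number passes through each point at time $0$.

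Given two product tori $\cM(\rho^-)$ and $\cM(\rho^+)$, we take overlapping balls $B_k$ that shrink to $\rho^\pm$ when $k\to\pm\infty$, and we let $\delta_k\to0$. The orbit of Theorem~\ref{ThmA} converges to $\cM(\rho^\pm)$ when $t\to\pm\infty$. This proves the second item.

For the first, we take $\rho^-=\rho^+=\rho$, with all the balls close to $\rho$ and all the $\delta_k$ small. We also require $\rho\notin\overline{B_0}$ and $\delta_0<\dist(\cM(\overline{B_0}),\cM(\rho))$. Then the orbit stays in the given neighbourhood and is not contained in the torus.

For the third, we let the radii and the $\delta_k$ tend to zero when $k\to+\infty$, with centres accumulating at every point of $\R^m$. The forward limit set of the orbit meets every $\cM(\rho)$. It is closed and invariant, so it contains each product torus on which all orbits are dense.

\section{Proof of Theorem \ref{ThmB}}

We use the following case of the suspension theorem of S. Kuksin and J. P\"oschel~\cite{KP94}.

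\begin{proposition}\label{KP}
Let $B\subset\R^n$ be a ball and $\sigma>0$. There are $\varepsilon_1,\sigma',C>0$ such that every real analytic exact symplectic map $\Psi$ with $|\Psi-\Psi_0|_\sigma\le\varepsilon\le\varepsilon_1$ coincides on $\T^n\times B$ with the time-one map of a Hamiltonian $\frac12|r|^2+f(\theta,r,t)$. The function $f$ is $1$-periodic in $t$, real analytic, and bounded by $C\varepsilon$ on the complex $\sigma'$-neighbourhood of $\T^n\times B\times\T$.
\end{proposition}

We may multiply a Hamiltonian by a positive constant and change $(\vartheta,I)$ into $(-\vartheta,-I)$. So it suffices to treat $\Omega=(\omega,1)$. Then $n=d-1\ge3$ and the coordinates of $\omega$ are irrational. We take $\Psi$ as in Theorem~\ref{ThmA}, with $\varepsilon$ small, and we apply Proposition~\ref{KP} with $B$ centred at $\omega$. Let $\Phi^t$ be the resulting flow from time $0$ to time $t$. With $e$ the action conjugate to $t$, we let
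\[
K(\theta,t,r,e)=e+\tfrac12|r|^2+f(\theta,r,t).
\]

The map $(\theta,t)\mapsto\Phi^t(\theta-t\omega,\omega)$ is $1$-periodic in $t$, because $\Psi(\theta,\omega)=(\theta+\omega,\omega)$. Lifting it to $\{K=0\}$, we obtain a real analytic embedding $\vartheta\mapsto(\Theta(\vartheta),R(\vartheta))$ of $\T^d$ in $\T^d\times\R^d$. It conjugates the linear flow of frequency $\Omega$ to the flow of $K$. For $\varepsilon$ small, $\Theta$ is $C^1$-close to the identity, hence a diffeomorphism. The torus is Lagrangian: the pull-back of the symplectic form is invariant by a non-resonant linear flow, so it has constant coefficients, and it is exact. The homoclinic orbits of $\cT_\omega$ given by Corollary~\ref{CorA} lift to orbits of $\{K=0\}$ homoclinic to this torus, in arbitrarily small neighbourhoods of it.

The Hamiltonian $K+\frac12K^2$ has the same flow as $K$ on $\{K=0\}$. Its Hessian with respect to $(r,e)$ is
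\[
(1+K)\,\partial^2K+\partial K\otimes\partial K .
\]
This matrix is positive definite near $\{K=0\}$, since $\partial_r^2K$ is close to the identity and $\partial_eK=1$. Finally, the change of variables
\[
(\vartheta,I)\mapsto\big(\Theta(\vartheta),\,R(\vartheta)+(\partial\Theta(\vartheta)^{T})^{-1}I\big)
\]
is symplectic and affine in $I$. It preserves convexity and puts $K+\frac12K^2$ in the form~\eqref{Kol}. This proves Theorem~\ref{ThmB}.

\appendix

\section{Minimal orbits of twist maps}\label{AM}

Let $L$ be one of the $L_j$. A real sequence $y=(y_t)_{t\in\Z}$ is \emph{minimal} if each of its finite segments minimizes $\sum L(y_t,y_{t+1})$ with fixed endpoints. It is then stationary, and the corresponding orbit is called minimal. The \emph{translates} of $y$ are the sequences $(y_{t+a}+b)_t$ with $a,b\in\Z$. A set of sequences is \emph{ordered} if, of any two distinct members, one is strictly smaller than the other at all times. The following facts are classical, see~\cite{Ban88,MF94}.

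\begin{proposition}\label{AMfacts}
\begin{enumerate}
\item A minimal sequence has a rotation number $\rho$, with $|y_t-y_s-(t-s)\rho|\le1$, and its translates are ordered. Every real $\rho$ occurs. Limits of minimal sequences are minimal, and the rotation number is continuous.
\item The minimal sequences with a given irrational rotation number are ordered.
\item For $\rho=p/q$ in lowest terms, the minimal sequences with $y_{t+q}=y_t+p$, called periodic, are the minima of the action over a period, and they are ordered. Any other minimal sequence with this rotation number is heteroclinic. That is, it lies strictly between two neighbouring periodic ones, and it is asymptotic to one of them at $-\infty$ and to the other at $+\infty$.
\item The orbits on an invariant continuous graph are minimal.
\item The mean action of a minimal sequence is a function $\beta(\rho)$ of its rotation number. This function is strictly convex and superlinear.
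\end{enumerate}
\end{proposition}

It follows that the points of a minimal heteroclinic are distinct modulo $1$, and that each of them is isolated in the closure of the set they form in $\T$.

For $\xi\in\R$, we define $L^\xi$ and the (free) $\xi$-minimizers as in Section~\ref{Gates}. A $\xi$-minimizer is minimal. A variation can insert in it a long piece of any other minimal sequence, with two bounded jumps. Hence its rotation number is the unique minimum point $\rot(\xi)$ of $\beta(\rho)-\xi\rho$. The function $\rot$ is continuous, non-decreasing and onto.

A \emph{reduced Lagrangian} for $\xi$ is a non-negative function of the form
\[
\ell(y,y')=L^\xi(y,y')+\alpha+u(y)-u(y'),
\]
with $\alpha\in\R$ and $u$ Lipschitz and $1$-periodic. A sequence is \emph{null} if $\ell(y_t,y_{t+1})=0$ for all $t$. A null sequence is a $\xi$-minimizer.

\begin{proposition}\label{weak}
For every $\xi$ there is a reduced Lagrangian with a null sequence. The constant $\alpha$ and the Lipschitz constant of $u$ are bounded when $\xi$ is bounded.
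\end{proposition}
\begin{proof}
The discrete weak KAM theorem (see~\cite{GTh11}) gives $\alpha$ and a continuous periodic $u$ with $u(y')=\min_y\{u(y)+L^\xi(y,y')+\alpha\}$. By periodicity, the minimum is attained with $y'-y$ bounded, which gives the bounds. Choosing minimum points successively produces a null half-sequence, and a limit of its shifts is null.
\end{proof}

\section{Generic conditions}

Results like the first proposition below go back to Zehnder~\cite{Zeh73}; see~\cite{BFLS26} for analytic billiards. We include a proof for our class of maps.

\begin{proposition}\label{genV}
Condition (H1) holds for a residual set of $(V_1,\dots,V_m)$.
\end{proposition}
\begin{proof}
It suffices to treat one $j$ and one rotation number $p/q$. We write $V=V_j$ and $a(u)=\pi^{-2}\sin^2\pi(u-\omega_j)$. If a stationary sequence has one increment in $\omega_j+\Z$, then all its increments are equal, and its rotation number is irrational. So $a_t=a(y_{t+1}-y_t)$ is positive for all $t$ along the minimal sequences of rotation number $p/q$.

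Let $P$ be a periodic one. We add to $V$ a small positive multiple of $\prod_{t=1}^q\sin^2\pi(y-P_t)$. Then the translates of $P$ become the only minima of the action over a period. The second variation at $P$, which was non-negative, gains a positive diagonal term. Uniqueness together with positive definiteness is an open property. So it holds on an open dense set, on which $P$ depends locally smoothly on $V$.

We work locally in this set. Let $P^-$ and $P^+$ be neighbouring translates of $P$, in either order. Let $Y_t(V)=P^-_t$ for $t<0$ and $Y_t(V)=P^+_t$ for $t\ge0$. For $y=Y(V)+\zeta$ with $\zeta\in\ell^2(\Z)$, we define
\[
\mathcal F(V,\zeta)=\big(\partial_2L(y_{t-1},y_t)+\partial_1L(y_t,y_{t+1})\big)_{t\in\Z}\in\ell^2(\Z).
\]
This map is smooth. The operator $\partial_\zeta\mathcal F$ is self-adjoint. It is Fredholm of index zero, being a compact perturbation of the direct sum of two positive definite operators on half-lines.

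We claim that the differential of $\mathcal F$ is onto at a minimal heteroclinic $y$. Let $\psi$ be orthogonal to its range. Then $\psi\in\ker\partial_\zeta\mathcal F$, so $\psi$ decays exponentially. The variation of $Y(V)$ is a bounded sequence, so it does not contribute to the scalar product with $\psi$. Thus, for all $W\in\cA_1$,
\[
\sum_t\Big(\psi_ta_tW'(y_t)+(\psi_{t+1}-\psi_t)\,a'(y_{t+1}-y_t)W(y_t)\Big)=0 .
\]
By density, this holds for all $W\in C^1(\T)$. We take $W$ supported near the isolated point $y_t$, with $W(y_t)=0$ and $W'(y_t)=1$, and we obtain $\psi_t=0$. This proves the claim.

The zeros of $\mathcal F$ at which its differential is onto form a separable Banach manifold. Its projection to the variable $V$ is a smooth Fredholm map of index zero. By the Sard--Smale theorem~\cite{Sma65}, the regular values form a residual set. For such $V$, the operator $\partial_\zeta\mathcal F$ is invertible at every minimal heteroclinic from $P^-$ to $P^+$.
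\end{proof}

\begin{proposition}\label{genG}
Assume (H1). Then (H2) holds for a residual set of $G$.
\end{proposition}
\begin{proof}
There are countably many pairs $(\rho,i)$, so we fix one. The sum $D=D_G$ is linear in $G$ and continuous for the $C^1$ norm. Let $\chi$ be a smooth function on $\T$ with $\chi(\Gamma_0)=1$ and $\chi(\Gamma_t)=0$ for $t\ne0$.

Let $i=n$. For $G=\chi(\theta^{j_0})$, we have $D_G(\varphi)=\cos2\pi(\varphi+q\omega_n)-\cos2\pi\varphi$. This is not identically zero, since $\omega_n$ is irrational. Trigonometric polynomials are $C^1$-dense, so $\{G:D_G\equiv0\}$ is a proper closed subspace of $\cA_m$.

Let $i<n$. For $z\in\T\times\R$, let $y(z)$ be the stationary sequence of the orbit of $z$ under $f_i$. The $t$-th term of $D_G(y(z))$ is $O(e^{-\lambda|t|})$. Its Lipschitz constant in $z$ is $O(e^{\Lambda|t|})$, where $\Lambda$ depends only on $f_i$. Hence $z\mapsto D_G(y(z))$ is H\"older, with an exponent $\nu>0$ independent of $G$.

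We fix an integer $N>2/\nu$. Let $Z$ be the open set of the $z$ for which $y_0,\dots,y_{N+q}$ are distinct modulo $1$, and let
\[
\mathcal D_zG=\big(D_G(y(f_i^kz))\big)_{0\le k<N}\in\R^N .
\]
For $G=W(\theta^i)\chi(\theta^{j_0})$, the $k$-th entry is $W(y_{k+q})-W(y_k)$. If $z\in Z$, these entries can be prescribed at will. By density, $\mathcal D_z:\cA_m\to\R^N$ is onto.

Therefore each point of $Z$ has a compact neighbourhood $Z'$ for which there are $G_1,\dots,G_N\in\cA_m$ such that the matrix $M(z)=(\mathcal D_zG_1,\dots,\mathcal D_zG_N)$ is invertible on $Z'$. Given $G$, the parameters $\tau\in\R^N$ such that $\mathcal D_z(G+\sum\tau_lG_l)=0$ for some $z\in Z'$ form the image of $Z'$ under the $\nu$-H\"older map $z\mapsto-M(z)^{-1}\mathcal D_zG$. This image has Hausdorff dimension at most $2/\nu<N$. Hence the set of the $G$ with $\mathcal D_zG\ne0$ for all $z\in Z'$, which is open, is also dense. Countably many sets $Z'$ cover $Z$, and the claim follows.
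\end{proof}

\end{document}
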